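\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}

\title{Link homology and closed exotic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\cS{\mathcal{S}}
\def\BN{\mathrm{BN}}
\def\rot{\mathrm{rot}}
\def\tb{\mathrm{tb}}
\def\ev{\mathrm{ev}}
\def\lra{\longrightarrow}

\begin{document}
\maketitle
\baselineskip 14pt

\begin{abstract} We show that link homology detects exotic smooth structures on
closed oriented four-manifolds. The invariant is the skein lasagna module of
Bar-Natan's rank two Frobenius extension of $\F_2[H].$ This module has a free
summand for certain hypersurfaces in abelian threefolds, and is divisible by $H$
for other smooth manifolds homeomorphic to them. No gauge theory or Floer theory
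is used.
\end{abstract}

\begin{center} \emph{AMS Subject Classification: } 57K18, 57K41, 57R55 \end{center}

\vspace{0.15in}

{\bf A Frobenius system.} Let $R=\F_2[H]$ and $A=R[x]/(x^2-Hx),$ with
$$\epsilon(1)=0,\quad \epsilon(x)=1,\quad
\Delta(1)=1\otimes x+x\otimes 1+H\,1\otimes 1,\quad \Delta(x)=x\otimes x.$$
This is the system $\mathcal{F}_6$ of Khovanov [Kh2], and its link homology was
found by Bar-Natan [BN]. We place $1,x\in A$ in degrees $1,-1$ and give $H$
degree $-2.$

Let $C(D)$ be the complex of the cube of resolutions of a link diagram $D.$ It is
graded by the number $r$ of $1$-smoothings and by the degree $\delta$ in the
tensor powers of $A.$ The differential raises $r$ by one and lowers $\delta$ by
one. If $D$ is oriented, with $n_-$ negative crossings and writhe $w,$ the usual
homological and quantum degrees are
\begin{equation}\label{degrees}
h=r-n_-,\qquad q=\delta+h+w.
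\end{equation}
We write $\BN(L)$ for the homology. An oriented link cobordism $S$ induces a map
of bidegree $(0,\chi(S)).$

The base change $H=0$ gives the homology of [Kh1] modulo $2.$ The base change
$H=1$ gives the analogue of Lee's theory [L], [T], which has a basis $e_o$ indexed
by all orientations $o$ of $L.$ In this basis a cobordism $S$ from $L_0$ to $L_1$
acts by
\begin{equation}\label{lee}
e_o\longmapsto \sum_O e_{O|L_1},
\end{equation}
the sum over the orientations $O$ of $S$ that extend $o.$ See [R, Section 4] and
[MTV]; the nonzero coefficients which appear there are all $1$ over $\F_2.$ The
\emph{support} of $v\in\BN(L)$ is the set of those $o$ for which $e_o$ occurs in
the specialization of $v$ at $H=1.$ The substitution $x\mapsto x+H$ is an
automorphism of the Frobenius system. It induces a bigraded involution of $\BN(L)$
which reverses every orientation in the support.

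In [Kh2] the two specializations are held together in one graded module, and the
Rasmussen invariant is read from its free part. We apply this idea to
four-manifolds.

\vspace{0.1in}

{\bf Skein lasagna modules.} Let $M$ be a smooth oriented four-manifold, possibly
noncompact. A \emph{filling} $F$ of $M$ consists of finitely many disjoint
\emph{input balls} $B_i$ in the interior of $M,$ a compact oriented surface
$\Sigma$ properly embedded in their complement, with boundary the union of links
$L_i\subset\partial B_i,$ and \emph{labels} $v_i\in\BN(L_i).$ The sphere
$\partial B_i$ is oriented as the boundary of the complement of $B_i.$

The skein lasagna module $\cS(M)$ is the $R$-module spanned by fillings, modulo
isotopy, multilinearity in the labels, and the following relation. A ball whose
boundary misses the inputs and is transverse to $\Sigma$ may be turned into a
single input. Its label is the image of the labels inside it under the map of the
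surface inside it. A filling is homogeneous if its labels are, and then
$$q(F)=\chi(\Sigma)+\sum_i q(v_i)$$
is an even integer. The \emph{class} of $F$ is the class of $\Sigma$ in
$H_2(M,\cup B_i;\Q)=H_2(M;\Q).$ The relations preserve degree and class.

The construction is due to Morrison, Walker and Wedrich [MWW1], who treat
equivariant theories in [MWW2]. The version for Bar-Natan's theory was studied by
Sullivan [Su]. In these papers the surfaces are framed. Framings play no role
below, and Propositions~\ref{exotic} and \ref{summand} hold with or without them.

Ren and Willis [RW] used the undeformed module and its Lee deformation to
distinguish two homeomorphic knot traces. This was the first proof without
analysis that exotic compact orientable four-manifolds exist; Nahm [Na] has since
shortened it. As far as we know, all exotic manifolds detected by link homology so
far are open or have boundary, and it has been an open problem whether skein
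lasagna modules can detect closed ones (see [Ma] for a survey). The closed
manifolds known to have nonzero undeformed module, such as
$\overline{\mathbb{CP}}{}^2$ and $S^1\times S^3,$ have $b_2^+=0,$ while the module
vanishes for $\mathbb{CP}^2$ and $S^2\times S^2$ [RW], [SZ]. Our main result is

\begin{prop}\label{exotic} There are homeomorphic closed oriented smooth
four-manifolds $X$ and $X'$ such that
$$\cS(X)/H\cS(X)\neq 0,\qquad \cS(X')/H\cS(X')=0.$$
One can take $X$ to be a complex projective surface with fundamental group $\Z^6.$
\end{prop}

The nonvanishing is a case of the following statement.

\begin{prop}\label{summand} Let $X$ be a closed connected complex surface whose
fundamental group is free abelian and whose universal cover is Stein. Then the
empty filling generates a direct summand of $\cS(X)$ isomorphic to $R.$
\end{prop}

We first bound the degrees of fillings in the universal cover, using a filtration
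of $C(D)$ by winding numbers. The passage to closed manifolds is
Proposition~\ref{descent}, which carries the bound down an infinite cyclic cover
by a parity argument.

\vspace{0.1in}

\emph{Remark:} Seiberg--Witten invariants also distinguish $X$ from $X'$; what is
new is that link homology does. We do not obtain simply connected examples. Nor do
we decide whether the undeformed module of [MWW1] separates $X$ from $X'.$ That
module need not equal $\cS(X)/H\cS(X),$ since homology does not commute with base
change.

\vspace{0.1in}

{\bf Counting orientations.} Let $F$ be a filling of $M.$ Call an orientation $O$
of $\Sigma,$ not necessarily the given one, \emph{admissible} if it induces on
each $L_i$ an element of the support of $v_i.$ It has a class $[O]\in H_2(M;\Q).$
For $\beta\in H_2(M;\Q)$ let $n_\beta(F)\in\F_2$ be the parity of the number of
admissible orientations of class $\beta.$

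This parity is additive in each label and does not change when a label is
multiplied by $H.$ By (\ref{lee}), it does not change when a ball is turned into
an input. Hence there is an $R$-linear map
$$\ev:\cS(M)\lra R[H^{-1}]$$
which sends a homogeneous filling of class $0$ to $n_0(F)H^{-q(F)/2}$ and kills
fillings of other classes. It sends the empty filling to $1.$ To prove
Proposition~\ref{summand} it suffices to show that $\ev$ takes values in $R.$

\vspace{0.1in}

{\bf Winding numbers.} Recall that at a $0$-smoothing a traveller who arrives
along the upper strand turns left. A \emph{state} $\sigma$ of $D$ is a complete
smoothing together with an orientation of each of its circles. A state orients
every edge of $D$ and so defines a $1$-cycle on $D,$ its \emph{flow}.

Shade the complement of the circles as a checkerboard, with the unbounded region
white. Let $e_\sigma\in C(D)$ carry $x$ on the circles which have white on their
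left, and $x+H$ on the others. These elements form a basis of $C(D)[H^{-1}],$ and
$e_o$ is the class of $e_\sigma$ for the Seifert state of $o.$ We have
$x(x+H)=0,$ and both $u=x$ and $u=x+H$ satisfy $u^2=Hu$ and
$\Delta(u)=u\otimes u.$ Therefore a saddle kills $e_\sigma$ unless it respects the
orientations, in which case it takes $e_\sigma$ to a power of $H$ times the
element of the resulting state. In particular, $C(D)[H^{-1}]$ is a direct sum of
complexes indexed by flows.

Let $b_\sigma$ be obtained from $e_\sigma$ by putting $1$ on every
counterclockwise circle. The $b_\sigma$ form a basis of $C(D)$ over $R,$ and
$$\delta(b_\sigma)=\rot(\sigma),$$
the number of counterclockwise circles minus the number of clockwise ones. Since
$H=x+(x+H),$ we have
\begin{equation}\label{triangular}
b_\sigma=H^{-k}\sum_{\sigma'}e_{\sigma'},
\end{equation}
where $\sigma'$ runs over the states obtained by reversing any subset of the $k$
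counterclockwise circles of $\sigma.$ Such a reversal can only lower winding
numbers.

Mark finitely many points in the complement of $D,$ and let $\omega(\sigma)$ be
the vector of winding numbers of the flow of $\sigma$ about them. Let $I$ be a set
of integer vectors which is closed under lowering coordinates. By
(\ref{triangular}),
$$C_I:=\mathrm{span}_R\{b_\sigma\mid\omega(\sigma)\in I\}
=C(D)\cap\mathrm{span}_{R[H^{-1}]}\{e_\sigma\mid\omega(\sigma)\in I\}.$$
The second description shows that $C_I$ is a subcomplex, and that it is respected
by births, deaths and saddles away from the marked points. The homotopy
equivalences for Reidemeister moves in [BN], and their homotopies, are sums of
local cobordisms. So a move away from the marked points induces homotopy
equivalences on all quotients $C_I/C_{I'},$ $I'\subset I.$ For the second move
they preserve $\delta.$ Gradings and filtrations by winding numbers go back to
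Asaeda, Przytycki and Sikora [APS] and to Roberts [Ro].

For a $1$-cycle $\varphi$ on a diagram and a crossing $c,$ let $j_c(\varphi)$ be
the net amount of $\varphi$ entering $c$ along the two upper half-edges. For a
flow it is $-2,$ $0$ or $2.$

\begin{prop}\label{flows} $C_I/C_{I'}$ has a finite filtration whose successive
quotients are indexed by the flows $\varphi$ with
$\omega(\varphi)\in I\setminus I'.$
\begin{enumerate}
\item If $j_c(\varphi)=2$ for some $c,$ the quotient is acyclic.
\item If $j_c(\varphi)=0$ for all $c,$ then $\varphi$ is an orientation of the
link. The quotient is free of rank one. Its generator has $r$ equal to the number
of negative crossings and $\delta$ equal to the Whitney index of this oriented
diagram.
\item All other quotients become acyclic when $H$ is inverted.
\end{enumerate}
\end{prop}

\emph{Proof:} Mark a point in every region of $D,$ and refine the resulting
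partial order on flows to a total order. This gives the filtration. The quotient
for $\varphi$ has the basis $b_\sigma,$ with $\sigma$ of flow $\varphi.$

If $j_c=0,$ exactly one smoothing of $c$ is compatible with $\varphi.$ If
$j_c=\pm2,$ both are. Changing the $0$-smoothing to the $1$-smoothing takes
$b_\sigma$ to $H^ab_{\sigma'}$ in the quotient, where
$\rot(\sigma)-1=\rot(\sigma')-2a$ for degree reasons. When $j_c=2,$ both arcs
arrive along the upper strand. They turn left in $\sigma$ and right in $\sigma',$
so $\rot(\sigma')=\rot(\sigma)-1$ and $a=0.$ When $j_c=-2,$ the turns are opposite
and $a=1.$ Thus the quotient is a tensor product of complexes
$R\stackrel{1}{\lra}R,$ one for each crossing with $j_c=2,$ and
$R\stackrel{H}{\lra}R,$ one for each crossing with $j_c=-2.$ $\square$

\vspace{0.1in}

After inverting $H,$ the homology of $C_I/C_{I'}$ has the basis $e_o$ with
$\omega(o)\in I\setminus I',$ so its elements have supports too. Since the ground
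field is $\F_2,$ a $\delta$-homogeneous element of this localized homology is
determined by its degree and its support.

\vspace{0.1in}

{\bf Satellites.} Let $K$ be an oriented diagram with components $K_1,\dots,K_m.$
A \emph{pattern} $P$ is a list of tangle diagrams $P_1,\dots,P_m,$ where $P_i$
lies in a box and has $n_i$ endpoints on each of two opposite sides. The diagram
$P(K)$ is obtained by replacing $K_i$ with $n_i$ parallel strands in a thin ribbon
and inserting $P_i$ away from the crossings. Mark one point, outside the ribbons,
in each bounded region of $K.$

A flow $\varphi$ on $P(K)$ collapses to a $1$-cycle $\gamma$ on $K.$ The two have
the same winding numbers about the marked points, and these numbers determine
$\gamma.$ For each crossing $c$ of $K,$
\begin{equation}\label{telescope}
j_c(\gamma)=\sum_{c'}j_{c'}(\varphi),
\end{equation}
the sum over the crossings of $P(K)$ that come from $c.$ Indeed, the sum
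telescopes along each upper strand.

Orientations of the link $P(K)$ are the same as orientations of the annular
closures of the $P_i,$ so they form a set independent of $K.$ An orientation
collapses to $\sum\beta_iK_i$ for some $\beta\in\Z^m,$ which we call its
\emph{type}. Let $\omega_\beta$ be the winding vector of this cycle, and put
$$G_\beta(K,P)=C_{\{\omega\le\omega_\beta\}}/C_{\{\omega<\omega_\beta\}},\qquad
\rho_K(\beta)=\sum_i\beta_i\,\rot(K_i).$$
Here the order is coordinatewise, and $\rot(K_i)$ is the Whitney index.

\begin{prop}\label{companion} For any two diagrams $K,K'$ with $m$ components
there is an isomorphism between the homologies of $G_\beta(K,P)$ and
$G_\beta(K',P)$ which preserves supports and changes $\delta$ by
$\rho_{K'}(\beta)-\rho_K(\beta).$
\end{prop}

\emph{Proof:} Write $\rho=\rho_K(\beta).$ Suppose first that $P$ consists of
parallel strands. For the flows in $G_\beta(K,P)$ the left side of
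(\ref{telescope}) is zero. Such a flow either has a crossing with $j_{c'}=2$ or is
an orientation of type $\beta.$ All orientations of type $\beta$ have Whitney
index $\rho.$ They also have the same number $r_0$ of negative crossings, since a
crossing of sign $\pm1$ between $K_i$ and $K_j$ contributes
$(n_in_j\mp\beta_i\beta_j)/2.$ By Proposition~\ref{flows} the homology is free and
generated in bidegree $(r,\delta)=(r_0,\rho).$ Its rank is the number of
orientations of type $\beta,$ so every set of such orientations is the support of
exactly one element of degree $\rho.$

Next let $P$ be crossingless, with $t$ contractible circles in its annular
closures. A circle inside a box splits off as a tensor factor $A.$ After such
circles are removed, suppose that some arc of $P_i$ has both ends on one side of
the box. An innermost such arc joins two adjacent strands. Pull it along the
ribbon until it enters the box from the other side. This takes planar isotopies
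and second Reidemeister moves away from the marked points, and it lowers $n_i$ by
two. Repeating the process, we identify the homology of $G_\beta(K,P)$ with the
tensor product of $A^{\otimes t}$ and a module from the previous paragraph. The
identification preserves $\delta$ and supports.

So the homology is again free and lies in a single $r$-degree. This degree is the
$r_0$ computed from the original $n_i,$ because the classes $e_o$ lie there. As a
submodule of its localization, the homology is spanned by the following elements.
For an orientation $o$ of type $\beta$ and a set $T$ of contractible circles, take
the element of degree
$$\rho+2|T|-t$$
whose support consists of all orientations that agree with $o$ outside $T.$ This
description involves $K$ only through $\rho.$ Moreover, a saddle inside a box
lowers $\delta$ by one and acts on supports by (\ref{lee}), independently of $K.$

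For arbitrary $P,$ resolve only the crossings of $P.$ This presents
$G_\beta(K,P)$ as the total complex of a cube of complexes $G_\beta(K,P_v)$ with
$P_v$ crossingless, each with homology only in degree $r_0.$ Truncate each of them
by keeping the terms of degree less than $r_0$ and the cycles of degree $r_0.$ The
truncated cube maps by quasi-isomorphisms both to the original cube and to the
cube of homology groups. It contains the Seifert states $e_o,$ and both maps
respect them. We have just seen that the cube of homology groups, with these
elements distinguished up to powers of $H,$ depends on $K$ only through the shift
by $\rho.$ $\square$

\vspace{0.1in}

{\bf Legendrian companions.} Let $\Lambda=\Lambda_1\cup\dots\cup\Lambda_m$ be a
generic oriented Legendrian link in $(\mathbb{R}^3,\ker(dz-y\,dx)).$ We use the
same letter for its diagram in the $xy$-plane. The writhe of $\Lambda_i$ is
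$\tb(\Lambda_i),$ and its Whitney index is its rotation number. Let
$\overline{\Lambda}$ be the same plane curve with all crossings switched.

For a $1$-cycle $\gamma$ on $\Lambda$ let $a(\gamma)$ be the integral of its
winding number over the plane. This is a linear function of $\omega$ with positive
coefficients. Let $\ell_c>0$ be the difference of the two heights $z$ at the
crossing $c.$ As in Chekanov [Ch], Stokes' theorem and the equation $dz=y\,dx$
give
\begin{equation}\label{stokes}
a(\gamma)=-\int_\gamma y\,dx=-\sum_c\ell_c\,j_c(\gamma).
\end{equation}
In particular, $a$ vanishes on $\sum\beta_i\Lambda_i.$ In the basis $b_\sigma,$ a
term of the differential which changes $\omega$ strictly lowers $a.$ Hence, for
either companion $\Lambda$ or $\overline\Lambda,$ the complex $G_\beta$ is a
direct summand of $C_{\{a\le0\}}/C_{\{a<0\}}.$

If $a(\gamma)<0,$ then $j_c(\gamma)>0$ for some $c.$ By (\ref{telescope}) and
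Proposition~\ref{flows}, the subcomplex $C_{\{a<0\}}$ of $C(P(\Lambda))$ is
acyclic. Switching the crossings changes the sign of every $j_c,$ so the quotient
$C(P(\overline\Lambda))/C_{\{a\le0\}}$ is acyclic as well. We obtain maps
\begin{equation}\label{chain}
\BN(P(\overline\Lambda))\lra \mathrm{H}(G_\beta(\overline\Lambda,P)),\qquad
\mathrm{H}(G_\beta(\Lambda,P))\lra \BN(P(\Lambda))
\end{equation}
which preserve $\delta.$ The first keeps exactly the orientations of type $\beta$
in the support, and the second preserves the support. The second map is in the
spirit of Plamenevskaya's class of a transverse link [P].

For $\alpha\in\Z^m$ write $\alpha^2=\sum\lambda_{ij}\alpha_i\alpha_j,$ where
$\lambda_{ij}$ is the linking number of $\Lambda_i$ and $\Lambda_j$ for $i\ne j,$
and $\lambda_{ii}=\tb(\Lambda_i)-1.$

\begin{prop}\label{cable} Let $L$ be the mirror image of the cable of $\Lambda$
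with $n_i$ copies of $\Lambda_i$ in the framing $\tb(\Lambda_i)-1.$ Give $L$ an
orientation of type $\alpha,$ and let $n=\sum n_i.$ Suppose that $v\in\BN(L)$ is
homogeneous and has an odd number of orientations of type $\beta$ in its support.
Then
$$q(v)+n\ \le\ \frac{\beta^2-3\alpha^2}{2}-|\rho_\Lambda(\beta)|.$$
\end{prop}

\emph{Proof:} Let each $P_i$ be a positive full twist, so that
$P(\overline\Lambda)$ is a diagram of $L.$ For an orientation of type $\alpha$ the
writhe of $P_i$ is $\alpha_i^2-n_i.$ Let $U$ consist of $m$ standard Legendrian
unknots with disjoint projections. Each is a figure-eight curve of writhe $-1$ and
Whitney index $0.$ Then $P(U)$ is a diagram of the $n$-component unlink, and its
writhe is $-n$ for every orientation.

Apply to $v$ the first map in (\ref{chain}), then Proposition~\ref{companion} for
the pair $\overline\Lambda,U,$ and then the second map in (\ref{chain}) for $U.$
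The result is an element $v'$ of the homology $A^{\otimes n}$ of the unlink. Its
support has odd cardinality, and
$$\delta(v')=\delta(v)-\rho_\Lambda(\beta).$$
Since $\epsilon(x)=\epsilon(x+H)=1,$ the element $\epsilon^{\otimes n}(v')\in R$
is nonzero. Its degree is $q(v')+n,$ which equals $\delta(v')$ by (\ref{degrees}).
The ring $R$ lies in nonpositive degrees, so $\delta(v)\le\rho_\Lambda(\beta).$
The involution $x\mapsto x+H$ gives the same bound with $-\beta$ in place of
$\beta.$ Thus $\delta(v)\le-|\rho_\Lambda(\beta)|.$

An orientation of type $\alpha$ gives $P(\overline\Lambda)$ the writhe
$-\alpha^2-n,$ and likewise for $\beta.$ The degree $h(v)$ is that of $e_o$ with
$o$ of type $\beta.$ It is half the difference of the two writhes, namely
$(\beta^2-\alpha^2)/2.$ Now substitute into (\ref{degrees}). $\square$

\vspace{0.1in}

{\bf Stein surfaces.} For a complex surface $M$ and $\alpha,\beta\in H_2(M;\Q),$
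consider the following assertion:
\begin{equation}\label{bound}
\begin{array}{c}
\mbox{every homogeneous filling $F$ of class $\alpha$ with $n_\beta(F)=1$ has}\\[4pt]
\displaystyle q(F)\ \le\ \frac{\beta^2-3\alpha^2}{2}-|\langle c_1(M),\beta\rangle|.
\end{array}
\end{equation}

\begin{prop}\label{stein} If $M$ is a connected Stein surface, then (\ref{bound})
holds for all $\alpha$ and $\beta.$
\end{prop}

\emph{Proof:} We use the handle description of Stein domains [G], [CE]. A
connected Stein domain is built from $B^4$ and $1$-handles by attaching
$2$-handles along a Legendrian link with framings $\tb-1.$ If there are no
$1$-handles, the value of $c_1$ on a $2$-handle is the rotation number of its
attaching circle. A $1$-handle is cancelled, in the Weinstein sense, by a
Legendrian $2$-handle which runs over it once [CE], [DG].

The filling $F$ lies in a connected Stein domain $Z\subset M,$ a component of a
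sublevel set of an exhausting plurisubharmonic Morse function. Sort its admissible
orientations by their classes in $H_2(Z;\Q).$ Some class which maps to $\beta$
occurs an odd number of times, so it is enough to prove (\ref{bound}) in $Z.$
Attach further Legendrian $2$-handles to $Z,$ cancelling its $1$-handles. Since
only $2$-handles are added, $H_2(Z;\Q)$ injects into the homology of the larger
domain, and the new $c_1$ restricts to the old one. So we may assume that $Z$ is
$B^4$ with $2$-handles attached along a Legendrian link $\Lambda.$

Isotope $F$ so that its inputs lie in $B^4$ and its surface meets the $2$-handles
in $n$ discs parallel to the cores. Following Manolescu and Neithalath [MN], turn
a slightly smaller copy of $B^4$ into the only input. The surface now consists of
$n$ discs. By our orientation convention the input link is the link $L$ of
Proposition~\ref{cable}. If $v$ is its label, then $q(F)=q(v)+n.$ The class of an
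orientation of the discs is its type, and Proposition~\ref{cable} applies.
$\square$

\vspace{0.1in}

\emph{Remark:} For a closed connected surface of nonzero class $\alpha=\beta,$
this is the adjunction inequality for Stein surfaces, known from gauge theory
[LM]. Ren and Willis anticipated such behaviour of lasagna modules in
[RW, Conjecture 6.19], and Zhu [Z] proved nonvanishing results for Floer lasagna
modules of Stein domains. Here Proposition~\ref{stein} serves as the base of an
induction.

\vspace{0.1in}

{\bf Cyclic covers.} Let $M$ be a connected manifold with fundamental group
$\Gamma\cong\Z^k.$ Call a class in $H_2(M;\Q)$ \emph{spherical} if it maps to zero
in $H_2(\Gamma;\Q).$ By Hopf's theorem, these are the classes which come from the
universal cover. Since $H_2(\Gamma;\Z)$ is torsion-free, an integral class which
is spherical over $\Q$ comes from an integral class of the universal cover.
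Covering maps, and transfers of finite covers, preserve spherical classes.

\begin{prop}\label{descent} Let $M$ be a connected complex surface with
fundamental group $\Z^k,$ and $\widehat M$ a connected infinite cyclic cover of
$M.$ If (\ref{bound}) holds in $\widehat M$ for all spherical $\alpha,\beta,$ then
the same is true in $M.$
\end{prop}

\emph{Proof:} Let $F$ be a homogeneous filling of $M$ with surface $\Sigma$ and
class $\alpha,$ where $\alpha,\beta$ are spherical and $n_\beta(F)=1.$ The
preimage of $\Sigma$ in $\widehat M$ is not compact. We will close up a long piece
of it, at a cost which does not depend on the length.

Let $\tau$ generate the deck group. Choose a smooth function
$p:\widehat M\to\mathbb{R}$ with $p\circ\tau=p+1,$ such that $p^{-1}(0)$ is a
regular level transverse to the preimage of $\Sigma.$ After an isotopy which
shrinks the input balls, this level misses their preimages. It meets the preimage
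of $\Sigma$ in a compact link $J.$

\vspace{0.07in}

{\bf a.} \emph{Parity.} Let $N$ be a power of $2,$ and $M_N=\widehat M/\tau^N.$
The preimage of $F$ is a filling $F_N$ of $M_N$ with $q(F_N)=Nq(F).$ Let
$\alpha_N,\beta_N$ be the transfers of $\alpha,\beta.$ They are spherical, and
$$\alpha_N^2=N\alpha^2,\qquad \beta_N^2=N\beta^2,\qquad
\langle c_1,\beta_N\rangle=N\langle c_1,\beta\rangle.$$
The group $\Z/N$ permutes the admissible orientations of $F_N$ of class $\beta_N,$
and every orbit other than a fixed point has even size. The transfer is injective
over $\Q,$ so the fixed points are exactly the preimages of the admissible
orientations of $F$ of class $\beta.$ Hence $n_{\beta_N}(F_N)=1.$

It follows that some orientation $b$ of $J$ is induced by an odd number of
admissible orientations of $F_N$ of class $\beta_N.$ As $J$ has finitely many
orientations, one $b$ works for infinitely many $N.$ We fix this $b$ and consider
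only such $N.$

\vspace{0.07in}

{\bf b.} \emph{Caps.} Choose one of these numbers, $N_0,$ and one orientation of
$F_{N_0}$ of class $\beta_{N_0}$ which induces $b.$ Split the surface of $F_{N_0}$
into the part $\Sigma^+$ where this orientation agrees with the given one and the
part $\Sigma^-$ where it does not. Equip both with the given orientation, and cone
off their boundaries inside the input balls. They become integral cycles of the
spherical classes $(\alpha_{N_0}\pm\beta_{N_0})/2.$

Therefore $\Sigma^\pm$ is the sum of the image of a spherical cycle in
$\widehat M$ and the boundary of a $3$-chain. Lifting this chain simplex by
simplex, we find a compact spherical cycle $\zeta^\pm$ in $\widehat M$ whose image
is exactly $\Sigma^\pm.$ The preimage of $\Sigma^\pm$ is then
$\sum_{i\in\Z}\tau^{iN_0}\zeta^\pm.$ A long finite part of this sum is a compact
spherical cycle $\kappa^\pm$ which coincides with the preimage of $\Sigma^\pm$
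near $p^{-1}(0).$

On each side of $p^{-1}(0),$ replace the two cycles by homologous maps of oriented
surfaces, without changing them near that level. After a perturbation,
$\kappa^+\cup\kappa^-$ is an immersed closed surface with transverse double
points. Put a small input ball at each double point, and one more on each
component of each of the two halves. A sufficiently high power of $H$ times $e_o$
lifts to the homology over $R,$ so we can give these inputs homogeneous labels
with one-element supports. Choose them so that, on each half, the only admissible
orientation is the one which keeps $\kappa^+$ and reverses $\kappa^-.$ This
orientation induces $b$ on $J.$

Denote the resulting filling of $\widehat M$ by $E,$ and its halves by $E_{\le0}$
and $E_{\ge0}.$ Its class $\alpha_E=[\kappa^+]+[\kappa^-]$ and the class
$\beta_E=[\kappa^+]-[\kappa^-]$ of its admissible orientation are spherical. From
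now on $E$ is fixed.

\vspace{0.07in}

{\bf c.} \emph{Long fillings.} Let $\widehat F_N$ be the filling of $\widehat M$
made of $E_{\le0},$ the part of the preimage of $F$ in $p^{-1}[0,N],$ and
$\tau^NE_{\ge0}.$ Then
$$q(\widehat F_N)=Nq(F)+q(E).$$
Its admissible orientations $\widehat O$ correspond bijectively to the admissible
orientations $O$ of $F_N$ which induce $b.$ The projection
$\pi:\widehat M\to M_N$ satisfies
$$\pi_*[\widehat O]=[O]+\pi_*\beta_E.$$
By the choice of $b,$ an odd number of the $\widehat O$ have
$\pi_*[\widehat O]=\beta_N+\pi_*\beta_E.$ Hence there is a class
$\widehat\beta\in H_2(\widehat M;\Q)$ with
$$\pi_*\widehat\beta=\beta_N+\pi_*\beta_E,\qquad n_{\widehat\beta}(\widehat F_N)=1.$$
The class $\widehat\alpha$ of $\widehat F_N$ likewise has
$\pi_*\widehat\alpha=\alpha_N+\pi_*\alpha_E.$ The group $\pi_1(\widehat M)$ is a
direct summand of $\pi_1(M_N),$ so its second homology injects. Thus
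$\widehat\alpha$ and $\widehat\beta$ are spherical. Since $c_1$ is pulled back
from $M,$
$$\langle c_1,\widehat\beta\rangle=N\langle c_1,\beta\rangle+\langle c_1,\beta_E\rangle.$$

To compute $\widehat\beta^2,$ cone off the input links and perturb each of the
three pieces of the cycle inside its own region $p\le0,$ $0\le p\le N$ or
$p\ge N.$ Use the same push-off of $J$ at both ends. The middle piece and its
perturbation close up in $M_N,$ so they contribute $\beta_N^2.$ The two outer
pieces together contribute $\beta_E^2.$ The same argument applies to
$\widehat\alpha,$ and we get
$$\widehat\beta^2=N\beta^2+\beta_E^2,\qquad \widehat\alpha^2=N\alpha^2+\alpha_E^2.$$
Now (\ref{bound}) for $\widehat F_N$ gives
$$Nq(F)\le N\Big(\frac{\beta^2-3\alpha^2}{2}-|\langle c_1,\beta\rangle|\Big)+\mathrm{const},$$
with a constant which depends only on $E.$ Divide by $N$ and let $N$ grow.
$\square$

\vspace{0.1in}

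\emph{Proof of Proposition~\ref{summand}:} If $\pi_1(X)=\Z^k,$ the universal cover
is joined to $X$ by a tower of $k$ infinite cyclic covers. By
Propositions~\ref{stein} and \ref{descent}, assertion (\ref{bound}) holds in $X$
for all spherical classes. For $\alpha=\beta=0$ it says that $\ev$ takes values in
$R.$ So $\ev$ is a left inverse of the map $R\to\cS(X)$ given by the empty
filling. $\square$

\vspace{0.1in}

{\bf Spheres of positive square.} The next statement is the counterpart over $R$
of the vanishing theorem of Ren and Willis [RW, Theorem 1.4], and we follow their
method. It rests on Ng's theorem [Ng]: the integral Khovanov homology of an
oriented Legendrian link vanishes in bidegrees with $q-h<\tb.$ By universal
coefficients the same holds over $\F_2.$ Consequently, every element of $\BN$ in
such a bidegree is a multiple of $H.$

\begin{prop}\label{sphere} If $M$ contains an embedded sphere $S$ of
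self-intersection $d>0,$ then $\cS(M)=H\cS(M).$
\end{prop}

\emph{Proof:} Let $F$ be a filling. We may assume that $S$ misses its inputs and
meets $\Sigma$ transversely, in $l$ points. Let $B$ be a thin ball around a disc
in $S$ which contains these points, so that $\Sigma\cap B$ consists of $l$ discs.
The rest of $S$ is a disc disjoint from $\Sigma.$ Extend it slightly into $B,$ and
thicken $k$ parallel copies of it to disjoint $3$-balls. Add their boundary
spheres to $F,$ placing on each a small input inside $B$ labelled by $x.$ As
$\epsilon(x)=1,$ the element of $\cS(M)$ is unchanged.

Now turn $B$ into an input. Its label $v_k$ has $h=0$ and $q=l-2k.$ Its link
consists of a fixed link $L$ and $2k$ parallel copies of an unknot, with $k$
oriented each way. By our orientation convention the framing of these copies is
$-d.$ Make the unknot Legendrian with $\tb=-d,$ make $L$ Legendrian in its
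complement, and use Legendrian push-offs for the copies. Their orientations
cancel, so the whole link has Thurston--Bennequin number $\tb(L)$ for every $k.$
When $l-2k<\tb(L),$ the label $v_k$ is a multiple of $H,$ and so is $F.$ $\square$

\vspace{0.1in}

{\bf The exotic pair.} Let $V$ be the Milnor fibre of
$f=z_1^2+z_2^3+z_3^{13}.$ It is simply connected, its boundary is the Brieskorn
homology sphere $\Sigma(2,3,13),$ and its intersection form is even and
unimodular, of rank $24$ and signature $-16$ [Br], [Mi]. Akbulut and Kirby [AK]
showed that $\Sigma(2,3,13)$ bounds a smooth contractible manifold $W.$ Orient $W$
so that $\partial W=\partial V,$ and let
$$V'=W\,\#\,K3\,\#\,(S^2\times S^2).$$
The forms of $V$ and $V'$ are even, unimodular and indefinite, with equal ranks
and signatures, so they are isomorphic. Two smooth compact simply connected
four-manifolds with isomorphic forms, bounded by the same oriented integral
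homology sphere, are homeomorphic relative to the boundary [F], [Bo]. This applies
to $V$ and $V'.$

\vspace{0.1in}

\emph{Proof of Proposition~\ref{exotic}:} Take an abelian threefold $\C^3/\Gamma$
and a high power of an ample line bundle on it. We may assume that this power is
very ample and has sections $\theta_0,\theta_1$ such that $\theta_1(0)\ne0$ and
$\theta_0/\theta_1$ agrees with $f$ to high order at $0.$ An isolated critical
point is finitely determined, so $\theta_0/\theta_1=f$ in suitable local
coordinates. For small $t\neq0$ the zero set of $\theta_0-t\theta_1$ meets a
Milnor ball in a copy of $V.$ By transversality the same holds for all nearby
sections. By Bertini's theorem one of them cuts out a smooth surface $X,$ and
$V\subset X.$

The Lefschetz hyperplane theorem shows that $X$ is connected and that
$\pi_1(X)=\Gamma\cong\Z^6.$ The universal cover of $X$ is thus its preimage in
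$\C^3.$ This is a closed complex submanifold, hence Stein. By
Proposition~\ref{summand}, $\cS(X)\neq H\cS(X).$

Let $X'$ be obtained from $X$ by replacing $V$ with $V'.$ It is a closed oriented
smooth manifold homeomorphic to $X.$ It has $S^2\times S^2$ as a connected
summand, so it contains a sphere of square $2,$ for either orientation of $X'.$ By
Proposition~\ref{sphere}, $\cS(X')=H\cS(X').$ In particular, $X$ and $X'$ are not
diffeomorphic. $\square$

\vspace{0.1in}

Higher powers of the line bundle give surfaces of growing Euler characteristic, so
there are infinitely many such pairs. Universal covers were used earlier to
separate smooth structures on closed manifolds by Davis, Hayden, Huang, Ruberman
and Sunukjian [DHHRS]. A sphere lifts to the universal cover, but a general
filling does not, and this is why Proposition~\ref{descent} is needed to control
$\cS(X)$ itself.

\vspace{0.1in}

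{\bf Connected sums and the Rasmussen invariant.} The conclusion of
Proposition~\ref{summand} survives connected sums, although the Seiberg--Witten
invariants of a sum of two manifolds with $b_2^+>0$ vanish.

\begin{corollary}\label{sums} Let $M$ be a connected sum of any number of surfaces
as in Proposition~\ref{summand}. Then $\ev$ maps $\cS(M)$ onto $R.$ In particular,
$\cS$ distinguishes $X\#\cdots\#X\#X$ from the homeomorphic manifold
$X\#\cdots\#X\#X'.$
\end{corollary}

\emph{Proof:} Suppose that $\ev$ takes values in $R$ for $M_1$ and $M_2.$ Cut a
homogeneous filling $F$ of $M_1\#M_2$ of class $0$ along the neck. We get fillings
$F_1,F_2$ of class $0,$ each with one label missing. The two unlabelled links are
mirror images $L$ and $\overline L.$ Inserting a label in $F_1$ and applying $\ev$
defines a homomorphism $\BN(L)\to R$ of degree $q(F_1).$

The complexes of $L$ and $\overline L$ are dual [Kh2], and $R$ is a principal
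ideal domain. So this homomorphism is the pairing with some
$u\in\BN(\overline L)$ of quantum degree $q(F_1).$ At $H=1$ the two bases $e_o$
are dual to each other. Hence the support of $u$ consists of the orientations
which extend to an odd number of admissible orientations of $F_1$ of class $0.$
(An overall reversal between the two boundary conventions is removed by applying
$x\mapsto x+H$ to $u.$) Inserting $u$ in $F_2$ gives a filling of $M_2$ with the
same $q$ and the same $n_0$ as $F.$ Therefore $\ev(F)\in R.$ The last claim
follows from Proposition~\ref{sphere}. $\square$

\vspace{0.1in}

Let $s$ be the Rasmussen invariant over $\F_2.$ For a knot $K,$ the module
$\BN(K)$ contains an element of degree $s(K)-1$ whose support is a single
orientation [R], [MTV].

\begin{corollary} Let $M$ be as in Corollary~\ref{sums}, with an open ball
removed. If a knot $K$ in the boundary bounds a null-homologous connected oriented
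surface of genus $g,$ then $s(K)\le2g.$
\end{corollary}

\emph{Proof:} Label $K$ by this element. The filling has class $0,$ degree
$s(K)-2g,$ and exactly one admissible orientation, also of class $0.$ Its image
under $\ev$ is $H^{g-s(K)/2},$ which must lie in $R.$ $\square$

\vspace{0.1in}

For instance, the four-torus is covered by $\C^2$ and has an orientation-reversing
diffeomorphism. So $|s(K)|\le2g$ for null-homologous surfaces in any punctured
connected sum of four-tori.

\vspace{0.2in}

{\bf References}

\vspace{0.1in}

\noindent
[AK] S.~Akbulut and R.~Kirby, Mazur manifolds, \emph{Michigan Math. J.} 26 (1979),
259--284.

\noindent
[APS] M.~Asaeda, J.~Przytycki and A.~Sikora, Categorification of the Kauffman
bracket skein module of $I$-bundles over surfaces, \emph{Algebr. Geom. Topol.} 4
(2004), 1177--1210.

\noindent
[BN] D.~Bar-Natan, Khovanov's homology for tangles and cobordisms,
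\emph{Geom. Topol.} 9 (2005), 1443--1499.

\noindent
[Bo] S.~Boyer, Simply-connected 4-manifolds with a given boundary,
\emph{Trans. Amer. Math. Soc.} 298 (1986), 331--357.

\noindent
[Br] E.~Brieskorn, Beispiele zur Differentialtopologie von Singularit\"aten,
\emph{Invent. Math.} 2 (1966), 1--14.

\noindent
[Ch] Yu.~Chekanov, Differential algebra of Legendrian links, \emph{Invent. Math.}
150 (2002), 441--483.

\noindent
[CE] K.~Cieliebak and Ya.~Eliashberg, From Stein to Weinstein and back, Colloquium
Publications 59, AMS, 2012.

\noindent
[DHHRS] M.~Davis, K.~Hayden, J.~Huang, D.~Ruberman and N.~Sunukjian, Exotic
aspherical 4-manifolds, arXiv preprint, 2024.

\noindent
[DG] F.~Ding and H.~Geiges, Handle moves in contact surgery diagrams,
\emph{J. Topol.} 2 (2009), 105--122.

\noindent
[F] M.~Freedman, The topology of four-dimensional manifolds,
\emph{J. Differential Geom.} 17 (1982), 357--453.

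\noindent
[G] R.~Gompf, Handlebody construction of Stein surfaces, \emph{Ann. of Math.} 148
(1998), 619--693.

\noindent
[Kh1] M.~Khovanov, A categorification of the Jones polynomial,
\emph{Duke Math. J.} 101 (2000), 359--426.

\noindent
[Kh2] M.~Khovanov, Link homology and Frobenius extensions, \emph{Fund. Math.} 190
(2006), 179--190.

\noindent
[L] E.~S.~Lee, An endomorphism of the Khovanov invariant, \emph{Adv. Math.} 197
(2005), 554--586.

\noindent
[LM] P.~Lisca and G.~Mati\'c, Tight contact structures and Seiberg--Witten
invariants, \emph{Invent. Math.} 129 (1997), 509--525.

\noindent
[MTV] M.~Mackaay, P.~Turner and P.~Vaz, A remark on Rasmussen's invariant of
knots, \emph{J. Knot Theory Ramifications} 16 (2007), 333--344.

\noindent
[Ma] C.~Manolescu, From knots to four-manifolds, arXiv:2601.05425.

\noindent
[MN] C.~Manolescu and I.~Neithalath, Skein lasagna modules for 2-handlebodies,
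\emph{J. Reine Angew. Math.} 788 (2022), 37--76.

\noindent
[Mi] J.~Milnor, Singular points of complex hypersurfaces, Annals of Mathematics
Studies 61, Princeton, 1968.

\noindent
[MWW1] S.~Morrison, K.~Walker and P.~Wedrich, Invariants of 4-manifolds from
Khovanov--Rozansky link homology, \emph{Geom. Topol.} 26 (2022), 3367--3420.

\noindent
[MWW2] S.~Morrison, K.~Walker and P.~Wedrich, Invariants of surfaces in smooth
4-manifolds from link homology, arXiv preprint, 2024.

\noindent
[Na] G.~Nahm, The Rasmussen $s$-invariant and exotic 4-manifolds,
arXiv:2602.20138.

\noindent
[Ng] L.~Ng, A Legendrian Thurston--Bennequin bound from Khovanov homology,
\emph{Algebr. Geom. Topol.} 5 (2005), 1637--1653.

\noindent
[P] O.~Plamenevskaya, Transverse knots and Khovanov homology,
\emph{Math. Res. Lett.} 13 (2006), 571--586.

\noindent
[R] J.~Rasmussen, Khovanov homology and the slice genus, \emph{Invent. Math.} 182
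(2010), 419--447.

\noindent
[RW] Q.~Ren and M.~Willis, Khovanov homology and exotic 4-manifolds,
arXiv:2402.10452.

\noindent
[Ro] L.~Roberts, On knot Floer homology in double branched covers,
\emph{Geom. Topol.} 17 (2013), 413--467.

\noindent
[Su] I.~Sullivan, Bar-Natan skein lasagna modules and exotic surfaces in
4-manifolds, arXiv preprint, 2025.

\noindent
[SZ] I.~Sullivan and M.~Zhang, Kirby belts, categorified projectors, and the skein
lasagna module of $S^2\times S^2,$ arXiv preprint, 2024.

\noindent
[T] P.~Turner, Calculating Bar-Natan's characteristic two Khovanov homology,
\emph{J. Knot Theory Ramifications} 15 (2006), 1335--1356.

\noindent
[Z] K.~Zhu, On the nonvanishing of Floer lasagna modules, arXiv:2611.00830.

\end{document}
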